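\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\let\Re=\undefined \DeclareMathOperator{\Re}{Re}
\let\Im=\undefined \DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}
\def\ge{\geqslant}\def\le{\leqslant}
\def\e{\varepsilon}
\def\T{\mathbb T}\def\D{\mathbb D}\def\Z{\mathbb Z}
\def\K{\mathcal K}\def\Po{\mathcal P}

\begin{document}
\title{On the majorant of orthonormal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be any probability measure with infinite support on the unit circle, $\{\phi_n\}$ its orthonormal polynomials, and $\{\gamma_n\}$ its Schur parameters. We prove that
\[
\int_\T\max_{n\le N}|\phi_n|^2\,d\sigma\le C\Bigl(1+\sum_{j<N}|\gamma_j|^2\Bigr)
\]
with an absolute constant $C$. Thus, the polynomials of every Szeg\H{o} measure have a common majorant in $L^2(\sigma)$. A refined form of this bound settles a conjecture of Denisov, a quantitative version of the nonlinear Carleson problem. In the Steklov class, $\sup_n|\phi_n|$ belongs to $L^2(\T)$, and the exponent $2$ is optimal. As an application, we show that the largest possible Hausdorff dimension of the set where the polynomials of a Steklov measure grow like $n^\beta$ is $1-2\beta$.
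\end{abstract}
\maketitle

\part*{Introduction.}

Let the polynomials $\{P_n\}$ be orthonormal on $[-1,1]$ with an integrable weight $\rho\ge\delta>0$. Steklov \cite{St} expected the sequence $\{P_n(x)\}$ to be bounded at each interior point $x$. The question is usually studied on the unit circle $\T$. Let $m$ be the normalized Lebesgue measure, let $d\sigma=w\,dm+d\sigma_s$ be a probability measure with infinite support, and let $\{\phi_n\}$ and $\{\gamma_n\}$ be its orthonormal polynomials and Schur parameters. The Steklov class $S_\delta$ is given by the condition $w\ge\delta$ a.e. It lies in the Szeg\H{o} class, where the two sides of
\begin{equation}\label{szego}
-\sum_{j\ge0}\ln(1-|\gamma_j|^2)=-\int_\T\ln w\,dm
\end{equation}
are finite. In these terms, Steklov's question concerns the majorant
\[
M(z)=\sup_{n\ge0}|\phi_n(z)|,\qquad z\in\T .
\]
Rakhmanov \cite{Ra} showed that $M$ can be infinite at a point. The exact rate of growth at one point was found by Aptekarev, Denisov, and Tulyakov.

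\begin{theorem}[\cite{ADT}]\label{adt}
Let $\delta\in(0,1)$. Then
\[
C(\delta)\sqrt n<\sup_{\sigma\in S_\delta}\|\phi_n\|_{L^\infty(\T)}\le\sqrt{(n+1)/\delta},\qquad C(\delta)>0.
\]
Moreover, for any positive sequence $\beta_n\to0$ there is $\sigma\in S_\delta$ such that $\|\phi_n\|_{L^\infty(\T)}\ge\beta_n\sqrt n$ for infinitely many $n$.
\end{theorem}

This leaves open how much of Steklov's conjecture is true, that is, how large $M$ is as a function on $\T$. It was noticed in \cite{ADT} that this is a question about an analog of Carleson's maximal function. In the Szeg\H{o} class it is known as the nonlinear Carleson problem.

The Ces\`aro means of $|\phi_n|^2$ are well understood \cite{MNT,BN}. Maximal estimates follow from the Menshov--Rademacher theorem if $\sum|\gamma_j|^2\ln^2(j+2)<\infty$, and from the method of Christ and Kiselev \cite{CK} if $\{\gamma_j\}\in\ell^p$, $p<2$ (see \cite{D1}). For $p=2$, Muscalu, Tao, and Thiele \cite{MTT} conjectured a weak-type bound for the maximal \emph{logarithm} of the transfer matrix and proved it in a Cantor group model. Poltoratski studied the almost everywhere convergence for Dirac systems in \cite{P1}. In \cite{P2}, he obtained a weak-type estimate for this logarithm on certain regular sets, under an additional condition on the potential. Denisov \cite{D2} showed that $\phi_n^*$ can diverge everywhere for a Szeg\H{o} measure, because of its argument. For the modulus of the monic polynomials $\Phi_n$, he proposed in \cite[Section 4]{D1} the inequality
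\begin{equation}\label{wq}
\int_\T\sup_n|\Phi_n|^2d\sigma\le1+\nu\bigl(\|\{\gamma_j\}\|_{\ell^2}\bigr),\qquad\lim_{t\to0}\nu(t)=0,
\end{equation}
for small $\|\{\gamma_j\}\|_{\ell^2}$. It is called wqNCC-I there. As noted in \cite{D1}, it implies a bound for the integral of the maximal logarithm of the transfer matrix.

In this paper we estimate $M$ itself, in the best possible norm. Our main results are the next two theorems. The first one has no assumptions on $\sigma$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every $\sigma$ and all $0\le N\le N'<\infty$,
\begin{equation}\label{main-eq}
\int_\T\max_{N\le n\le N'}|\phi_n|^2\,d\sigma\le C\Bigl(1+\sum_{N\le j<N'}|\gamma_j|^2\Bigr).
\end{equation}
In particular, $M\in L^2(\sigma)$ for every Szeg\H{o} measure.
\end{theorem}

\begin{theorem}\label{tail}
For every $\eta>0$ there is $C(\eta)$ such that, for every Szeg\H{o} measure and every $N\ge0$,
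\begin{equation}\label{tail-eq}
\int_\T\sup_{n\ge N}|\phi_n|^2\,d\sigma\le1+\eta+C(\eta)\sum_{j\ge N}\ln\frac1{1-|\gamma_j|^2}\,.
\end{equation}
In particular, \eqref{wq} is true. Moreover, $\phi_n\to0$ a.e.\ with respect to $\sigma_s$, and $|\phi_n|^2w\to1$ a.e.\ with respect to $m$.
\end{theorem}

The very last assertion is the circle version of the convergence statement in \cite{P1}, and we claim no priority for it. The results of \cite{P1,P2} are not used below. For the problem of Steklov, we get the following answer.

\begin{theorem}\label{stek}
Let $\delta\in(0,1)$.
\begin{itemize}
\item[1.] If $\sigma\in S_\delta$, then $\int_\T M^2dm\le C\delta^{-1}\ln(e/\delta)$. There is $\sigma\in S_\delta$ for which $M$ belongs to no $L^p(m)$ with $p>2$.
\item[2.] If $\sigma\in S_\delta$ and $\beta\in(0,1/2]$, then $|\phi_n(z)|=o(n^\beta)$ outside a set of zero $(1-2\beta)$-dimensional Hausdorff measure.
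\item[3.] For all $\sigma$ in a weak-$(\ast)$ residual subset of $S_\delta$ and all $\beta\in(0,1/2)$,
\[
\dim_H\Bigl\{z\in\T:\ \limsup_{n\to\infty}\frac{\ln|\phi_n(z)|}{\ln n}\ge\beta\Bigr\}=1-2\beta .
\]
\end{itemize}
\end{theorem}

{\bf Remark.} The right hand side of \eqref{main-eq} has the correct order. Indeed, $\int z|\phi_n|^2d\sigma=-\overline\gamma_n\gamma_{n-1}$, where $\gamma_{-1}=-1$ (see \eqref{khr} below). Let $|\gamma_0|,\ldots,|\gamma_{N'}|$ tend to $1$ in such a way that these moments tend to distinct points of $\T$. The probability measures $|\phi_n|^2d\sigma$ then concentrate at distinct points, and both the integral and the bracket in \eqref{main-eq} tend to $N'-N+1$.
\smallskip

A few words about the proof. We regard the Schur iterates $f_n(\zeta)$ as points of the hyperbolic plane. First, we show that $f_n(e^{i\theta-y})$ is small unless $n$ is within $O(1/y)$ of a finite set $W(\theta)$. This step follows the scheme of Carleson's proof \cite{Ca} (see also \cite{LT}): we select rectangles in the phase plane on a sequence of levels and remove exponentially small exceptional sets. As in \cite{MTT}, Bessel's inequality has to be replaced by a monotonicity argument. Ours uses the entropy formula of Bessonov and Denisov \cite{BD}, and the new device is to cut the Schur algorithm into pieces along a random walk in the disk.

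Second, we dominate $M^2$ by a sum of functions $\chi_I|\phi_n|^2$, where $I$ is an arc and $\int_I|\phi_n|^2d\sigma\lesssim m(I)$. Another cutting argument bounds the total length of these arcs. It is this step that gives an estimate for $M$ rather than for $\ln M$, and that takes care of the singular part of $\sigma$.

The two steps occupy the first two parts of the paper. The third part contains the applications to the Steklov class on the circle and on the interval. A lemma on conjugate functions is proved in the Appendix.
\smallskip

We use the following notation. We write $F_1\lesssim F_2$ if $F_1\le CF_2$, and $F_1\sim F_2$ if also $F_2\lesssim F_1$. The constants $C,c>0$ are absolute unless stated otherwise, and $\e\ll1$ means that $\e>0$ is below a suitable absolute constant. The Poisson integral is denoted by $\Po$. Distances between angles are taken modulo $2\pi$. A Schur function is an analytic map $f:\D\to\D$, and $f(x,y)$ stands for $f(e^{ix-y})$. For $u,v\in\D$, let
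\[
\varrho(u,v)=\Bigl|\frac{u-v}{1-\overline vu}\Bigr|,\qquad d(u,v)=\operatorname{artanh}\varrho(u,v).
\]
Both are metrics that are not increased by Schur functions, and $d$ has the length element $|du|/(1-|u|^2)$. Finally,
\[
q(u)=\frac{|u|^2}{1-|u|^2}=\sinh^2d(0,u),\qquad L(u)=\ln\frac1{1-|u|^2}=2\ln\cosh d(0,u).
\]
So, $L$ is $2$-Lipschitz with respect to $d$, and $2d(0,u)-2\ln2\le L(u)\le2d(0,u)$.

\part{Schur's algorithm: the size of the iterates}

\section{Basic facts and the entropy.}

In this part, $\{\gamma_j\}_{j\in\Z}\subset\D$ is a sequence such that $\gamma_j=0$ for $j<0$ and
\[
E=\sum_jL(\gamma_j)<\infty .
\]

\subsection{The recursion.}
Let $f_n$ be the Schur function with the parameters $\gamma_n,\gamma_{n+1},\ldots$ For $|\zeta|\le1$, put
\[
T_j(\zeta)u=\frac{\gamma_j+\zeta u}{1+\overline\gamma_j\zeta u},\qquad T_{a,b}=T_a\circ\cdots\circ T_{b-1},\qquad a\le b .
\]
Then $f_a(\zeta)=T_{a,b}(\zeta)f_b(\zeta)$. The maps $T_{a,b}(\zeta)$ do not increase $d$, and they are isometries if $|\zeta|=1$. Hence, for $z\in\T$, the formula
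\[
d_z(a,b)=d_z(b,a)=d(0,T_{a,b}(z)0),\qquad a\le b,
\]
defines a pseudometric on $\Z$.

\begin{lemma}\label{elem}
\begin{itemize}
\item[1.] If $f,g$ are Schur functions and $f-g=O(\zeta^k)$ at the origin, then $\varrho(f(\zeta),g(\zeta))\le2|\zeta|^k$. This applies if their first $k$ Schur parameters coincide.
\item[2.] If $\varrho(u,v)\le\eta\le1/2$, then $q(u)\le6q(v)+3\eta^2$.
\item[3.] If $|\zeta|,|\zeta'|\le1$ and the points $u_j\in\D$ satisfy $u_j=T_j(\zeta)u_{j+1}$ for $a\le j<b$, then
\begin{equation}\label{orbit}
d(u_a,T_{a,b}(\zeta')u_b)\le|\zeta-\zeta'|\sum_{a<j\le b}\frac{|u_j|}{1-|u_j|^2}\,.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
For the first claim, take an automorphism $\tau$ of $\D$ with $\tau(f(\zeta))=0$ and apply the Schwarz lemma to $(\tau\circ f-\tau\circ g)/2$. The second one follows from $\sinh(s+s')\le e^{s'}\sinh s+\sinh s'$. For the third one, we have
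\[
d(T_j(\zeta)u,T_j(\zeta')u)=d(\zeta u,\zeta'u)\le|\zeta-\zeta'|\,|u|/(1-|u|^2),
\]
because the segment $[\zeta u,\zeta'u]$ lies in the disk of radius $|u|$. The maps $T_j(\zeta')$ do not increase these errors, so it remains to add them.
\end{proof}

\subsection{The entropy.}
For a Schur function $f$ with $L(f)\in L^1(m)$, define
\[
H(f,\zeta)=\Po[L(f)](\zeta),\qquad\K(f,\zeta)=H(f,\zeta)-L(f(\zeta)).
\]
Since $L$ is convex, $\K(f,\cdot)$ is nonnegative and superharmonic. The Szeg\H{o} formula for Schur functions \cite[Section 2.7]{Si} reads $H(f_a,0)=\sum_{j\ge a}L(\gamma_j)\le E$. Put
\[
h_\zeta(u)=L(u)-L(\zeta u)=\ln\bigl(1+(1-|\zeta|^2)q(u)\bigr).
\]
The difference $L(f_j)-L(\zeta f_{j+1})=L(\gamma_j)+2\ln|1+\overline\gamma_j\zeta f_{j+1}|$ is bounded and harmonic. This gives the identity of \cite{BD}:
\begin{equation}\label{bd}
\K(f_a,\zeta)=\K(f_b,\zeta)+\sum_{a<j\le b}h_\zeta(f_j(\zeta)).
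\end{equation}

By the \emph{piece} $(a,b,c)$, where $a<b\le\infty$ and $c\in\D$, we mean the Schur function $g=T_{a,b}(\cdot)c$, and we write $g_j=T_{j,b}(\cdot)c$ for $a\le j\le b$. If $b=\infty$, we agree that $g_j=f_j$ and $g=f_a$. The identity \eqref{bd} holds for $\{g_j\}$ as well. Fix $\zeta\in\D$ and $a<n<b$, and let $\widetilde g$ be the piece $(a,n,g_n(\zeta))$. Then $\widetilde g_j(\zeta)=g_j(\zeta)$ for $a\le j\le n$. Since $\K$ vanishes on constants,
\begin{equation}\label{freeze}
\K(g,\zeta)=\K(\widetilde g,\zeta)+\K(g_n,\zeta).
\end{equation}
In other words, a piece can be cut in two without changing the total entropy at a given point.

\subsection{The random walk.}\label{walk}
Given heights $2\ge y_1\ge y_2\ge\ldots\ge y_k>0$, consider the Markov chain $X_i=e^{\sqrt{-1}\,\theta_i-y_i}$ in which $\theta_1$ is uniform and $X_{i+1}$ is distributed according to the harmonic measure of the circle $|\zeta|=e^{-y_{i+1}}$ seen from $X_i$. If $y_{i+1}=y_i$, then $X_{i+1}=X_i$. Every $\theta_i$ is uniform. If $s=y_i-y_j>0$, the conditional density of $\theta_j$ given $\theta_i$ is the Poisson kernel, which is
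\begin{equation}\label{kernel}
\sim\frac{s}{s^2+|\theta_i-\theta_j|^2}\,.
\end{equation}
Along this walk, started from the origin, $H(g,\cdot)$ is a martingale and $\K(g,\cdot)$ is a supermartingale. For $H$, we can add a last step to the height $0$ and use the boundary value $L(g)$ there.

\section{The Packing Lemma.}

Let $\e\ll1$ and $\ell=\ln(1/\e)$. For $\zeta=e^{ix-y}$ with $0<y\le2$ and $n\in\Z$, we call the pair $(\zeta,n)$ \emph{$\e$-heavy} if
\[
\sum_{|j-n|\le\ell/y}h_\zeta(f_j(\zeta))>\e^2 .
\]
The \emph{rectangle} of this pair is $I\times\omega$, where $I$ is the arc $[x-y,x+y]$ and $\omega$ is the real interval $[n-5\ell/y,\,n+5\ell/y]$.

\begin{lemma}[The Packing Lemma]\label{pack}
If the $\e$-heavy pairs $(\zeta_i,n_i)$ have pairwise disjoint rectangles $I_i\times\omega_i$, then
\[
\sum_iy_i\lesssim\e^{-4}E .
\]
\end{lemma}

\begin{proof}
We can assume that the family is finite and $y_1\ge y_2\ge\ldots$ Run the walk with these heights. Call $i$ \emph{visited} if $|\theta_i-x_i|\le\e^2y_i$. This has probability $\e^2y_i/\pi$ and implies $\varrho(X_i,\zeta_i)\le\e^2/2$. Call $i$ \emph{used} if it is visited and $\omega_i\cap\omega_k=\varnothing$ for all visited $k<i$.
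\smallskip

{\bf 1. Most of the visited indices are used.} Fix $k$ and consider all $i>k$ for which $\omega_i\cap\omega_k\ne\varnothing$. Their arcs $I_i$ do not meet $I_k$. Since $|\omega_i|\ge|\omega_k|$, each of these $\omega_i$ contains an endpoint of $\omega_k$, so the arcs $I_i$ cover no point more than twice. If both $k$ and $i$ are visited, then $|\theta_i-\theta_k|\ge|x_i-x_k|/2$. By \eqref{kernel}, the expected number of visited $i$ of this kind, given that $k$ is visited, is
\[
\lesssim\sum_i\frac{\e^2y_iy_k}{|x_i-x_k|^2}\lesssim\e^2y_k\int_{|x-x_k|\ge y_k}\frac{dx}{|x-x_k|^2}\lesssim\e^2 .
\]
This is less than $1/2$. Therefore,
\begin{equation}\label{used}
\mathbb E\,\#\{\text{used }i\}\ge\frac12\,\mathbb E\,\#\{\text{visited }i\}=\frac{\e^2}{2\pi}\sum_iy_i .
\end{equation}

{\bf 2. Each used index takes away some entropy.} We keep a finite collection of pieces. At the start it consists of one function $f_a$, with $a$ to the left of all $\omega_i$. The collection is changed only at the used times $i$, and each change removes a part of $\omega_i$ from the interval of one piece. So, at a used time $i$, we have $\omega_i\subset(a,b)$ for some current piece $g=(a,b,c)$. Let $a',b'$ be the integers for which $\{j:|j-n_i|\le\ell/y_i\}=\{j:a'<j\le b'\}$. Replace $g$ by the two pieces
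\[
(a,a',g_{a'}(X_i))\qquad\text{and}\qquad(b',b,c).
\]
By \eqref{freeze} and \eqref{bd}, the sum of $\K(\cdot,X_i)$ over the collection drops by
\[
\Delta_i=\sum_{a'<j\le b'}h_{\zeta_i}(g_j(X_i)).
\]
Here $b-j\ge4\ell/y_i$, so the first claim of Lemma \ref{elem} gives
\[
\varrho(g_j(X_i),f_j(\zeta_i))\le2\e^4+\e^2/2\le\e^2 .
\]
The sum has at most $3\ell/y_i$ terms and $1-|\zeta_i|^2\le2y_i$. By the second claim of the same Lemma,
\[
\e^2<\sum_{a'<j\le b'}h_{\zeta_i}(f_j(\zeta_i))\le6\Delta_i+18\ell\e^4 .
\]
Thus, $\Delta_i\ge\e^2/12$.

The sum of $\K$ over the collection is nonnegative, it starts from $\K(f_a,0)\le E$, and a step of the walk does not increase its expectation. Hence, the expected sum of all drops is at most $E$, and $\mathbb E\,\#\{\text{used }i\}\le12\e^{-2}E$. It remains to compare this with \eqref{used}.
\end{proof}

\section{The iterates away from the exceptional indices.}

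\subsection{One index.}
Suppose that $(\zeta,n)$ is not $\e$-heavy and put $t=1-|\zeta|^2$. Since $e^h-1\le2h$ for $h\in[0,1]$, we have
\begin{equation}\label{mass}
t\sum_{|j-n|\le\ell/y}q(f_j(\zeta))\le2\e^2 .
\end{equation}
We will combine this with the inequality $|u|/(1-|u|^2)\le\sqrt{q(u)}+q(u)$. The next Lemma says that $f_n$ is close to an antianalytic function at all such points.

\begin{lemma}\label{left}
There are Schur functions $f_n^-$ such that $\varrho\bigl(f_n(\zeta),\overline{f_n^-(\zeta)}\bigr)\le4\e$ whenever the pair $(\zeta,n)$ is not $\e$-heavy.
\end{lemma}

\begin{proof}
Let $f_j^-=0$ for $j\le0$ and
\begin{equation}\label{leftrec}
f_{j+1}^-=\zeta\,\frac{f_j^--\overline\gamma_j}{1-\gamma_jf_j^-}\,.
\end{equation}
Fix $\zeta$ and put $a=n-[\ell/y]-1$. Define
\[
v_a=f_a(\zeta),\qquad v_{j+1}=\overline\zeta\,\frac{v_j-\gamma_j}{1-\overline\gamma_jv_j}\,.
\]
Then $\overline v_n$ is the value at $\zeta$ of the function obtained by running \eqref{leftrec} from the constant $\overline v_a$. This function agrees with $f_n^-$ to order $n-a\ge\ell/y$ at the origin. So, $\varrho(v_n,\overline{f_n^-(\zeta)})\le2\e$.

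The map $v_j\mapsto v_{j+1}$ is $|\zeta|$-Lipschitz with respect to $d$, and it sends $f_j(\zeta)$ to $|\zeta|^2f_{j+1}(\zeta)$. By the Cauchy--Schwarz inequality and \eqref{mass},
\[
d(v_n,f_n(\zeta))\le\sum_{a<j\le n}|\zeta|^{n-j}\frac{t|f_j(\zeta)|}{1-|f_j(\zeta)|^2}\le\sqrt2\,\e+2\e^2\le2\e .\qedhere
\]
\end{proof}

For $0<y\le1$, consider the truncated cone
\[
\Gamma(\theta,y)=\{e^{ix-s}:\ y/2\le s\le2,\ |x-\theta|\le3s\}.
\]
The triple $(\theta,y,n)$ is \emph{$\e$-light} if no pair $(\zeta,n)$ with $\zeta\in\Gamma(\theta,y)$ is $\e$-heavy. This property is preserved if $y$ increases. In the Appendix, we deduce the following from Lemma \ref{left}.

\begin{lemma}\label{tree}
Let $\e\ll1$ and $n\in\Z$.
\begin{itemize}
\item[1.] If $(\theta,y,n)$ is $\e$-light and $y\le s\le s'\le1$, then $d(f_n(\theta,s),f_n(\theta,s'))\lesssim\e\ln(s'/s)$.
\item[2.] Let $J$ be an arc of length $r\le1$. Let $Y$ be the set of those $\theta\in J$ for which there is $y<r$ such that $(\theta,y,n)$ is $\e$-light and $d(f_n(\theta,y),f_n(\theta,r))>\sqrt\e$. Then the outer measure of $Y$ is $\lesssim r\exp(-c/\sqrt\e)$.
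\end{itemize}
\end{lemma}

\subsection{All indices.}
We come to the main result of this part.

\begin{theorem}\label{small}
Let $\lambda\ll1$ and $A=100\ln(1/\lambda)$. There are sets $W(\theta)\subset\Z$ such that $\#W(\theta)$ is dominated by a function with integral at most $C(\lambda)E$, and
\[
|f_n(\theta,2^{-p})|\le\lambda\qquad\text{whenever}\qquad p\in\{0,1,\ldots\}\quad\text{and}\quad\dist(n,W(\theta))>A2^p .
\]
\end{theorem}

\begin{proof}
Let $\e_k=2^{-k}\lambda^3$ and $\ell_k=\ln(1/\e_k)$, $k\ge0$. An $\e_k$-heavy pair is also $\e_{k+1}$-heavy.
\smallskip

{\bf 1. The choice of $W$.} For each $k$, we select a family $\mathcal A_k$ of $\e_k$-heavy pairs $\alpha=(e^{ix_\alpha-y_\alpha},n_\alpha)$ with disjoint rectangles. At the step $p=0,1,\ldots$, we add pairs with $2^{-p}<y\le2^{1-p}$ for as long as the rectangles can be kept disjoint. By the Packing Lemma, each step terminates and $\sum_{\mathcal A_k}y_\alpha\lesssim\e_k^{-4}E$.

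The rectangle of any $\e_k$-heavy pair $(e^{ix-s},j)$ meets the rectangle of some $\alpha\in\mathcal A_k$ with $y_\alpha\ge s/2$. Then $|x-x_\alpha|\le3y_\alpha$ and $|j-n_\alpha|\le15\ell_k/s$. Consequently, if $|j-n|\le1/y$ and $(\theta,y,j)$ is not $\e_k$-light, there is $\alpha\in\mathcal A_k$ such that
\begin{equation}\label{near}
y_\alpha\ge y/4,\qquad|\theta-x_\alpha|\le9y_\alpha,\qquad|n-n_\alpha|\le31\ell_k/y .
\end{equation}

For $\alpha\in\mathcal A_0$, let $Y_{0,\alpha}$ be the whole arc $|\theta-x_\alpha|\le9y_\alpha$. For $\alpha\in\mathcal A_{k+1}$, cover this arc by $36$ arcs of length $r_\alpha=y_\alpha/2$, and apply the second claim of Lemma \ref{tree} to each of them, with $n=n_\alpha$ and $\e=\e_k$. The resulting sets are contained in a measurable set $Y_{k+1,\alpha}$ of measure $\lesssim\e_k^5y_\alpha$. Put
\[
W(\theta)=\{n_\alpha:\ \alpha\in\mathcal A_k,\ \theta\in Y_{k,\alpha},\ k\ge0\}.
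\]
The required bound on $\#W$ holds because
\[
\sum_{k,\alpha}|Y_{k,\alpha}|\lesssim\e_0^{-4}E+\sum_k\e_kE .
\]

{\bf 2. The partition of the radius.} Fix $\theta$, $n$, and $y_0=2^{-p}$ such that $\dist(n,W(\theta))>A/y_0$. Call a height $y\in\{1,1/2,\ldots,y_0\}$ \emph{$k$-clean} if $(\theta,y,j)$ is $\e_k$-light for all $j$ with $|j-n|\le1/y$. A $(k+1)$-clean height is $k$-clean. By \eqref{near} and $A\ge31\ell_0$, the height $y_0$ is $0$-clean. Let $y_k$ be the smallest $k$-clean height, and put $y_k=1$ if there is none. Then $y_0\le y_1\le\ldots$, and we claim that
\begin{equation}\label{stage}
d(f_n(\theta,y_k),f_n(\theta,y_{k+1}))\lesssim\sqrt{\e_k}\,.
\end{equation}
This will finish the proof. Indeed, the first claim of Lemma \ref{tree} gives
\[
d(f_n(\theta,y_k),f_n(\theta,1))\lesssim\e_k\ln(1/y_0)\to0,\qquad k\to\infty,
\]
and $|f_n(\theta,1)|\lesssim\e_0$ by \eqref{mass}. So, \eqref{stage} implies $|f_n(\theta,y_0)|\le C\sqrt{\e_0}\le\lambda$.
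\smallskip

{\bf 3. The proof of \eqref{stage}.} We can assume that $y_k<y_{k+1}$. Then $y_k$ is $k$-clean, and $y_{k+1}/2$ is not $(k+1)$-clean. Put $s=y_{k+1}/(62\ell_{k+1})$. By \eqref{near}, there is $\alpha\in\mathcal A_{k+1}$ with
\[
r_\alpha\ge y_{k+1}/16>s,\qquad|\theta-x_\alpha|\le9y_\alpha,\qquad|n-n_\alpha|\le1/s .
\]
Between the heights $\max(s,y_k)$ and $y_{k+1}$, the point $f_n(\theta,\cdot)$ moves by $\lesssim\e_k\ln(62\ell_{k+1})\lesssim\sqrt{\e_k}$, again by the first claim of Lemma \ref{tree}. It remains to compare the heights $y_k$ and $s$ when $y_k<s$.

In that case $|n-n_\alpha|\le1/y_k\le1/y_0$. Therefore, $(\theta,y_k,n_\alpha)$ is $\e_k$-light, and $n_\alpha\notin W(\theta)$. The latter shows that $\theta\notin Y_{k+1,\alpha}$, and so
\begin{equation}\label{top}
d(f_{n_\alpha}(\theta,y_k),f_{n_\alpha}(\theta,s))\le2\sqrt{\e_k}\,.
\end{equation}
Let $a=\min(n,n_\alpha)$, $b=\max(n,n_\alpha)$, and $z=e^{i\theta}$. Take $\zeta=e^{-y}z$ with $y=y_k$ or $y=s$. The pair $(\zeta,n)$ is not $\e_k$-heavy, and $t=1-|\zeta|^2$ satisfies $|\zeta-z|\le t$ and $t(b-a)\le2$. By \eqref{orbit}, \eqref{mass}, and the Cauchy--Schwarz inequality,
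\[
d\bigl(f_a(\zeta),T_{a,b}(z)f_b(\zeta)\bigr)\le2\e_k+2\e_k^2 .
\]
The isometry $T_{a,b}(z)$ is the same for both heights. Hence, replacing $n_\alpha$ by $n$ changes the left hand side of \eqref{top} by $O(\e_k)$, and \eqref{stage} follows.
\end{proof}

\part{The majorant. The proofs of Theorem \ref{main} and Theorem \ref{tail}}

\section{The Covering Lemma.}

Let $\sigma$ be a probability measure with infinite support, and let $f_n^\sigma$ be its Schur iterates. Khrushchev's formula (\cite{Kh}, see also \cite[Section 9.2]{Si}) states that
\begin{equation}\label{khr}
\int_\T\frac{\xi+\zeta}{\xi-\zeta}\,|\phi_n(\xi)|^2d\sigma(\xi)=\frac{1+\zeta b_n(\zeta)f_n^\sigma(\zeta)}{1-\zeta b_n(\zeta)f_n^\sigma(\zeta)},\qquad b_n=\frac{\phi_n}{\phi_n^*},\quad\zeta\in\D .
\end{equation}
Since $|b_n|\le1$, we get
\begin{equation}\label{khr2}
\frac{1-|f_n^\sigma(\zeta)|}{1+|f_n^\sigma(\zeta)|}\le\Po\bigl[|\phi_n|^2\sigma\bigr](\zeta)\le\frac{1+|f_n^\sigma(\zeta)|}{1-|f_n^\sigma(\zeta)|}\,.
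\end{equation}

Fix $0\le N\le N'\le\infty$, with $N$ finite, such that $E=\sum_{N\le j<N'}L(\gamma_j)<\infty$. Put $E'=E+1$ if $N'<\infty$ and $E'=E$ if $N'=\infty$. Let $r_p=\exp(-2^{-p})$.

\begin{lemma}[The Covering Lemma]\label{cover}
For every $\lambda\ll1$, there is a Borel set $Z\subset\T$ such that
\[
m(\T\setminus Z)+\int_{\T\setminus Z}\ \sup_{N\le n\le N'}|\phi_n|^2\,d\sigma\le C(\lambda)E' .
\]
If $N'<\infty$, then $Z$ is empty. If $N'=\infty$, then $|f_n^\sigma(r_pz)|\le3\lambda$ for all $z\in Z$, $n\ge N$, and $p\ge0$.
\end{lemma}

The proof takes the rest of this section, where the implied constants may depend on $\lambda$. We apply Part 1 to the sequence which equals $\gamma_j$ for $N\le j<N'$ and vanishes for other $j$. The symbols $f_n$, $T_j$, and $d_z$ refer to this sequence. We have
\begin{equation}\label{transfer}
|\phi_n(z)|\le e^{d_z(n,n')}|\phi_{n'}(z)|,\qquad z\in\T,\quad n,n'\in[N,N'] .
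\end{equation}
Indeed, the Szeg\H{o} recursion for the vector $(\phi_j,\phi_j^*)$ and the map $T_j(z)$ are given by the matrices
\[
\frac1{\sqrt{1-|\gamma_j|^2}}\begin{pmatrix}z&-\overline\gamma_j\\-\gamma_jz&1\end{pmatrix}
\qquad\text{and}\qquad
\frac1{\sqrt{1-|\gamma_j|^2}}\begin{pmatrix}z&\gamma_j\\\overline\gamma_jz&1\end{pmatrix}.
\]
The transpose of the first one is conjugate to the second one by $\operatorname{diag}(z,-1)$. A matrix in $U(1,1)$ that represents a map $T$ has norm $e^{d(0,T0)}$, and so does its inverse. Since $|\phi_j|=|\phi_j^*|$ on $\T$, we obtain \eqref{transfer}.

\subsection{The choice of the marks.}
Divide $\T$ into $2^p\lceil2\pi/\lambda\rceil$ equal half-open arcs starting from the point $1$, and call them the arcs of generation $p$. If $I$ is such an arc and $z_I$ is its center, then $\varrho(r_pz,r_pz_I)\le\lambda$ for $z\in I$.

Let $A$ and $W$ be as in Theorem \ref{small}. We first replace $W$ by sets that are constant on the arcs. Let $V_{-1}=\{N'\}$ if $N'<\infty$, and $V_{-1}=\varnothing$ otherwise. For $z$ in an arc $I$ of generation $p\ge0$, the set $V_p(z)$ is obtained by adding to $V_{p-1}(z)$ a maximal collection of integers $v$ such that $|f_v(r_pz_I)|>2\lambda$ and their distances to $V_{p-1}(z)$ and to each other exceed $2A2^p$. We use the same collection for all $z\in I$. By maximality,
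\begin{equation}\label{good0}
|f_j(r_pz)|\le3\lambda\qquad\text{if}\quad\dist(j,V_p(z))>2A2^p .
\end{equation}
Let $V(z)=\bigcup_pV_p(z)$, and let $p(v)$ be the least $p\ge0$ for which $v\in V_p(z)$. If $z=e^{i\theta}$ and $v\in V(z)\setminus V_{-1}$, then $|f_v(r_{p(v)}z)|>\lambda$. So, the interval $[v-A2^{p(v)},v+A2^{p(v)}]$ meets $W(\theta)$. These intervals are disjoint. Therefore,
\begin{equation}\label{countV}
\int_\T\#V(z)\,dm\lesssim E',
\end{equation}
and all the sets $V_p(z)$ are finite. We take $Z=\{z:V(z)=\varnothing\}$. By \eqref{good0} and \eqref{countV}, only the bound on the integral in Lemma \ref{cover} is left to prove.

Put $B=4A$ and
\[
D_z(x)=\min_{v\in V(z)}\bigl(B2^{p(v)}+|x-v|\bigr),\qquad
\Omega_p(z)=\{n\in\Z:\ B2^{p+1}\le D_z(n)<B2^{p+2}\},\quad p\ge-1,
\]
where $D_z=\infty$ on $Z$. For $z\notin Z$, the sets $\Omega_p(z)$ form a partition of $\Z$. The points $v$ with $p(v)\ge p+2$ do not affect $\Omega_p(z)$. So, $\Omega_p(z)$ is finite and is constant on each arc $I$ of generation $p+1$, and we denote it by $\Omega_p(I)$. If $p\ge0$ and $n\in\Omega_p(z)$, then $\dist(n,V_p(z))\ge B2^p$, and \eqref{good0} gives
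\begin{equation}\label{good}
|f_j(r_pz)|\le3\lambda\qquad\text{for}\quad|j-n|\le A2^p .
\end{equation}

Let $R$ be a large constant to be chosen later. We inspect the pairs $(I,n)$, where $I$ has generation $p+1$ and $n\in\Omega_p(I)\cap[N,N']$, one at a time in the order of increasing $p\ge0$. We declare $(I,n)$ a \emph{mark of level $p$} unless there is an earlier mark $(I',n')$ such that
\[
I'\supseteq I\qquad\text{and}\qquad d_z(n,n')\le R\quad\text{for all }z\in I .
\]
Let $\Omega=\bigcup_z\Omega_{-1}(z)$. Every element of $\Omega$ is within $B$ of one of the finitely many sets $V_0(z)$, so $\#\Omega\lesssim E'$ by \eqref{countV}. The construction and \eqref{transfer} give, for \emph{every} $z\notin Z$,
\[
\sup_{N\le n\le N'}|\phi_n(z)|^2\le\sum_{n\in\Omega,\ n\ge0}|\phi_n(z)|^2+e^{2R}\sum_{\text{marks }(I,n)}\chi_I(z)|\phi_n(z)|^2 .
\]
Let $(I,n)$ be a mark of level $p$. If $N'=\infty$, then $f_n^\sigma=f_n$. Otherwise, these functions share the first $N'-n\ge B2^p$ parameters. In both cases $|f_n^\sigma(r_pz_I)|\le3\lambda+2e^{-B}\le1/2$, and \eqref{khr2} yields $\int_I|\phi_n|^2d\sigma\lesssim2^{-p}\sim m(I)$. Hence,
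\begin{equation}\label{reduce}
\int_{\T\setminus Z}\ \sup_{N\le n\le N'}|\phi_n|^2d\sigma\lesssim E'+e^{2R}\sum_{\text{marks}}m(I).
\end{equation}

To estimate the last sum, fix $P$ and keep only the marks of levels at most $P$. Let $S<\infty$ be the sum of $m(I)$ over these marks. The marks whose arcs contain a given point $z$ have distinct indices, which we denote by $n_1<\ldots<n_{k(z)}$. Clearly, $\int k\,dm=S$. We will estimate
\[
\Lambda(z)=\sum_{1\le i<k(z)}d_z(n_i,n_{i+1})
\]
from both sides, with constants that do not depend on $R$ and $P$.

\subsection{The upper bound for $\Lambda$.}

\begin{lemma}\label{upper}
We have $\int_\T\Lambda\,dm\le C_1(E+S)$, where $C_1=C_1(\lambda)$.
\end{lemma}

\begin{proof}
Consider a piece $g=(a,b,0)$, an integer $n\in(a,b)$, and a point $\zeta\in\D$. Put $c=g_n(\zeta)$, and let $g^0=(a,n,0)$ and $\widetilde g=(a,n,c)$. Since $\widetilde g(\zeta)=g(\zeta)$, the identity \eqref{freeze} reads
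\[
H(\widetilde g,\zeta)+H(g_n,\zeta)=H(g,\zeta)+L(c).
\]
On $\T$, we have $d(g^0,\widetilde g)=d(0,c)$, so $L(g^0)\le L(\widetilde g)+2d(0,c)$. Thus,
\begin{equation}\label{cost}
H(g^0,\zeta)+H(g_n,\zeta)\le H(g,\zeta)+4d(0,c).
\end{equation}

Run the walk $X_0,\ldots,X_P,X_\infty$ of Section \ref{walk} with the heights $1,1/2,\ldots,2^{-P},0$. A mark $(I,n)$ of level $p$ is \emph{visited} if $X_p/r_p\in I$. This has probability $m(I)$. Start with the single piece $f_{N-1}$. At time $p$, go through the visited marks of level $p$. For each of them, unless $n$ is already an endpoint of a piece, replace the piece $(a,b,0)$ with $a<n<b$ by $(a,n,0)$ and $(n,b,0)$.

We apply \eqref{cost} with $\zeta=X_p$. If $b-n\le A2^p$, then $d(c,f_n(\zeta))\le d(0,f_b(\zeta))$. Otherwise, $\varrho(c,f_n(\zeta))\le2e^{-A}$. In both cases \eqref{good} implies $d(0,c)\le1$. So, each cut increases the sum of $H(\cdot,X_p)$ over all pieces by at most $4$. A step of the walk preserves the expectation of this sum, and the expected number of cuts is at most $S$. For the final collection of pieces, we get
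\[
\mathbb E\sum_gL(g(X_\infty))\le E+4S .
\]
The number of pieces with $b<\infty$ equals the number of cuts, and $L(g(z))\ge2d_z(a,b)-2\ln2$ for each of them. Therefore,
\begin{equation}\label{pieces}
\mathbb E\sum_{(a,b,0):\ b<\infty}d_{X_\infty}(a,b)\le E+3S .
\end{equation}

Now condition on $X_\infty=z$. Take two marks of levels $p<p'$ whose arcs $I,I'$ contain $z$. By \eqref{kernel}, the conditional density of $(X_p/r_p,X_{p'}/r_{p'})$ is $\gtrsim2^{p+p'}$ on $I\times I'$. So, both marks are visited with conditional probability at least $c(\lambda)>0$. The same is true for $p=p'$, when $I=I'$. If the marks with the indices $n_i$ and $n_{i+1}$ are both visited, then $[n_i,n_{i+1}]$ is a union of intervals $[a,b]$ of the final pieces, and $d_z(n_i,n_{i+1})$ does not exceed the sum of the corresponding $d_z(a,b)$. Different $i$ involve different pieces. Hence, the conditional expectation of the sum in \eqref{pieces} is at least $c(\lambda)\Lambda(z)$. It remains to recall that $X_\infty$ is uniformly distributed.
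\end{proof}

\subsection{The lower bound for $\Lambda$.}

\begin{lemma}\label{lower}
There is $C_2=C_2(\lambda)$ such that $\Lambda(z)\ge(R-C_2)\bigl(k(z)-2\#V(z)\bigr)$ whenever $R\ge C_2$ and $V(z)$ is finite.
\end{lemma}

\begin{proof}
If $V(z)=\varnothing$, then $k(z)=0$. Otherwise, write $D=D_z$. The difference of any two of the functions $x\mapsto B2^{p(v)}+|x-v|$ is monotone. So, the real line splits into at most $2\#V(z)$ intervals on each of which $D$ is linear with slope $\pm1$. It suffices to prove that $d_z(n,n')\ge R-C_2$ for any two marks $(I,n)$ and $(I',n')$ such that $z\in I\cap I'$ and $n,n'$ lie in the same interval.

Let $(I,n)$ be the later of the two marks, and let $p$ be its level. Then $I\subseteq I'$, and, by construction,
\begin{equation}\label{far}
d_{z'}(n,n')>R\qquad\text{for some }z'\in I .
\end{equation}
Let $J$ be the set of integers between $n$ and $n'$, including both. We have $2B\le D(j)\le2D(n)$ on $J$.

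Take $j\in J$, and let $j\in\Omega_s(z)$, so $s\ge0$. If $|j'-j|\le D(j)/16$, then $|j'-j|\le A2^s$. We apply \eqref{orbit} to the values of the iterates at $\zeta=r_sz$, with $\zeta'=z$. Together with \eqref{good}, this gives $d_z(j,j')\le C\lambda A$ with an absolute $C$. Since $\lambda\ll1$ and $A=100\ln(1/\lambda)$, we get $d_z(j,j')\le1/200$. A step of length $[D(j)/16]$ in the direction of growth of $D$ multiplies $D$ by at least $33/32$. Adding such steps, we obtain
\[
d_z(j,n)\le1+\frac14\Bigl|\ln\frac{D(n)}{D(j)}\Bigr|,\qquad j\in J .
\]
The numbers $D(j)$, $j\in J$, form an arithmetic progression with difference $\pm1$. Therefore,
\begin{equation}\label{slow}
\sum_{j\in J}e^{2d_z(j,n)}\lesssim\sum_{j\in J}\Bigl(\frac{D(n)}{D(j)}\Bigr)^{1/2}\lesssim D(n)\lesssim2^p .
\end{equation}

Let $\{u_j\}$ solve $u_j=T_j(z)u_{j+1}$ with $u_n=0$. Then $d(0,u_j)=d_z(j,n)$ and $|u_j|/(1-|u_j|^2)\le e^{2d_z(j,n)}$. Put $a=\min(n,n')$ and $b=\max(n,n')$. Since $|z-z'|\le2^{-p}$, the estimates \eqref{orbit} and \eqref{slow} give $d(u_a,T_{a,b}(z')u_b)\le C_2$. One of the points $u_a,u_b$ is zero, so
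\[
d_{z'}(a,b)\le d(0,u_a)+C_2+d(u_b,0)=d_z(a,b)+C_2 .
\]
Now \eqref{far} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cover}]
Take $R=C_2+2C_1$. The last two Lemmas give
\[
2C_1\Bigl(S-2\int_\T\#V\,dm\Bigr)\le C_1(E+S).
\]
Since $S$ is finite, \eqref{countV} implies $S\lesssim E'$ uniformly in $P$. We let $P\to\infty$ and use \eqref{reduce}.
\end{proof}

\section{The proofs of Theorem \ref{main} and Theorem \ref{tail}.}

\begin{proof}[Proof of Theorem \ref{main}]
Cut the range $[N,N']$ between $j$ and $j+1$ whenever $|\gamma_j|>1/2$. This produces at most $1+4\sum_{N\le j<N'}|\gamma_j|^2$ blocks. The other parameters satisfy $L(\gamma_j)\le2|\gamma_j|^2$. We apply the Covering Lemma with a fixed $\lambda$ to each block and add the results. The claim on $M$ follows by monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
Apply the Covering Lemma with $N'=\infty$ and denote the resulting set by $Z_N$. Let $E_N=\sum_{j\ge N}L(\gamma_j)$, and choose $\lambda$ so that $(1+3\lambda)/(1-3\lambda)\le1+\eta$. By \eqref{khr2},
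\[
(1+\eta)^{-1}\le\Po\bigl[|\phi_n|^2\sigma\bigr](r_pz)\le1+\eta,\qquad z\in Z_N,\quad n\ge N,\quad p\ge0 .
\]
As $p\to\infty$, this Poisson integral tends to $|\phi_n|^2w$ at $m$-a.e.\ point. It tends to infinity at $\sigma_s$-a.e.\ point, because $\phi_n$ has no zeros on $\T$. Thus, $\sigma_s(Z_N)=0$ and
\begin{equation}\label{onZ}
(1+\eta)^{-1}\le|\phi_n|^2w\le1+\eta\qquad\text{a.e.\ on }Z_N,\quad n\ge N .
\end{equation}
So, $Z_N$ contributes at most $1+\eta$ to the integral in \eqref{tail-eq}, and its complement contributes at most $C(\eta)E_N$. This proves \eqref{tail-eq}. Since $|\Phi_n|\le|\phi_n|$, we get \eqref{wq} with $\nu(t)=\inf_\eta(\eta+2C(\eta)t^2)$, $t\le1/2$.

Next, $\int\sup_{n\ge N}|\phi_n|^2d\sigma_s\le C(\eta)E_N\to0$ as $N\to\infty$, so $\phi_n\to0$ a.e.\ with respect to $\sigma_s$. Finally, $m(\T\setminus Z_N)\to0$. Hence, $m$-a.e.\ point belongs to some $Z_N$, and the last assertion follows from \eqref{onZ} since $\eta$ is arbitrary.
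\end{proof}

\part{Applications}

\section{The sets of growth in the Steklov class.}

\begin{proof}[Proof of Theorem \ref{stek}]
{\bf 1. The majorant.} For $\sigma\in S_\delta$, the formula \eqref{szego} gives $\sum|\gamma_j|^2\le\ln(1/\delta)$. Since $\sigma\ge\delta m$, the bound on $\int M^2dm$ follows from Theorem \ref{main}. Reproducing $\phi_n$ by the de la Vall\'ee Poussin kernel and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{vp}
|\phi_n(z)|^2\lesssim\int_\T\frac{n}{1+n^2|\xi-z|^2}\,M^2(\xi)\,dm(\xi),\qquad z\in\T,\quad n\ge1 .
\end{equation}
If $M\in L^p(m)$ with $p>2$, then H\"older's inequality yields $\|\phi_n\|_{L^\infty(\T)}=O(n^{1/p})$. This fails for the measure given by Theorem \ref{adt} with $\beta_n=1/\ln(n+2)$.
\smallskip

{\bf 2. The upper bound for the sets of growth.} Let $s=1-2\beta\in[0,1)$. Since $M^2$ is integrable, we have
\[
\int_{|\xi-z|<r}M^2dm=o(r^s),\qquad r\to0,
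\]
for all $z$ outside a set of zero $s$-dimensional Hausdorff measure \cite[Section 2.4.3]{EG}. At such $z$, we split the integral in \eqref{vp} into the parts $|\xi-z|\le1/n$ and $|\xi-z|\sim2^k/n$, $k\ge1$, and obtain $|\phi_n(z)|^2=o(n^{1-s})=o(n^{2\beta})$. Applying this to every $\beta'<\beta$, we also see that the dimension in the third claim is at most $1-2\beta$ for every $\sigma\in S_\delta$.
\smallskip

{\bf 3. The lower bound.} We use a category argument, as was done for Fourier series in \cite{BH}. The class $S_\delta$ is compact and metrizable in the weak-$(\ast)$ topology, and each $\phi_N$ depends on $\sigma$ continuously. Fix $\beta\in(0,1/2)$ and let $\kappa=1/(1-2\beta)$. For $k\ge2$, let $F_k$ be the union of the closed arcs of length $k^{-\kappa}/\ln k$ centered at the roots of unity of order $k$. The set
\[
U_k=\Bigl\{\sigma\in S_\delta:\ \min_{F_k}|\phi_N|>k^{\kappa\beta}/\ln k\ \text{ for some }N\in[k,3k^\kappa]\Bigr\}
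\]
is open. We claim that $\bigcup_{k\ge k_0}U_k$ is dense for every $k_0$.

Consider the probability measures $|\Pi|^{-2}dm$, where $\Pi$ is a polynomial with all zeros in $\D$ and $|\Pi|^{-2}>\delta$ on $\T$. They are dense in $S_\delta$. To see that, mix $\sigma$ with $m$, take a Fej\'er mean, approximate its reciprocal by a positive trigonometric polynomial, and apply the Fej\'er--Riesz theorem. Fix such $\Pi$, let $d$ be its degree, and choose $\delta'<1$ so that $\delta'|\Pi|^{-2}>\delta$ on $\T$. The constants below depend on $\Pi$, $\delta$, and $\delta'$.

Let $n=\lceil k^{\kappa-1}\rceil$. By Theorem \ref{adt}, a rotation, and Bernstein's inequality, there is $\mu\in S_{\delta'}$ such that
\begin{equation}\label{peak}
|\phi_n(e^{i\theta},\mu)|\ge c\sqrt n\ge ck^{\kappa\beta},\qquad|\theta|\le c/n .
\end{equation}
Let $\mu_k$ be the measure which is invariant under the rotation by $2\pi/k$ and is mapped to $\mu$ by $z\mapsto z^k$. We have $\mu_k\ge\delta'm$, and the Fourier coefficients of $\mu_k$ vanish outside $k\Z$. So, $\sigma_k=|\Pi|^{-2}\mu_k$ tends to $|\Pi|^{-2}m$ as $k\to\infty$, and $\sigma_k/\sigma_k(\T)\in S_\delta$ for large $k$.

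The polynomial $Q(z)=\Pi(z)\phi_n(z^k,\mu)$ has degree $N=nk+d$ and unit norm in $L^2(\sigma_k)$. For large $k$, we have $N\in[k,3k^\kappa]$. In $L^2(\mu_k)$, the function $\phi_n(z^k,\mu)$ is orthogonal to $z^l$ for $-k<l<nk$. Moreover, $1/\Pi=\sum_{l\ge0}c_lz^{-d-l}$ on $\T$, where $|c_l|\lesssim e^{-cl}$. Therefore,
\[
\int_\T Q\,\overline{z^j}\,d\sigma_k=\int_\T\phi_n(z^k,\mu)\,\overline{(z^j/\Pi)}\,d\mu_k=O(e^{-ck}),\qquad0\le j<N .
\]
The Gram matrix of the monomials in $L^2(\sigma_k)$ is bounded below by $\delta$. So, the projection of $Q$ onto the polynomials of degree less than $N$ is $O(Ne^{-ck})=o(1)$ uniformly on $\T$. It follows that $|\phi_N(\cdot,\sigma_k)|\ge|Q|-o(1)$ on $\T$. By \eqref{peak}, $\sigma_k/\sigma_k(\T)\in U_k$ for large $k$, and the claim is proved.

By Baire's theorem, a residual set of measures has the following property: for each rational $\beta\in(0,1/2)$, we have $\sigma\in U_k$ for infinitely many $k$. Take a sufficiently sparse sequence of these $k$. The set of points that belong to infinitely many of the corresponding $F_k$ has dimension at least $1/\kappa=1-2\beta$ (apply \cite[Example 4.7]{Fa} with any $s<1/\kappa$). At each of these points, $\limsup\ln|\phi_N|/\ln N\ge\beta$. For irrational $\beta$, we approximate $\beta$ by rational numbers from above.
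\end{proof}

\section{The original setting of Steklov.}

\begin{theorem}
Let the polynomials $\{P_n\}$ be orthonormal on $[-1,1]$ with an integrable weight $\rho\ge\delta>0$. Then
\[
\int_{-1}^1\sup_n|P_n(x)|^2\rho(x)\,dx<\infty .
\]
In particular, Steklov's conjecture is true for almost every $x$, with a bound that is square integrable in $x$.
\end{theorem}

\begin{proof}
We can assume that $\int\rho\,dx=1$. The probability measure $\sigma$ with the weight $w(e^{i\theta})=\pi\rho(\cos\theta)|\sin\theta|$ is in the Szeg\H{o} class. Its Schur parameters are real, and Szeg\H{o}'s formula \cite[Section 13.1]{Si} gives
\[
P_n(\cos\theta)=\frac{z^{-n}\bigl(\phi_{2n}(z)+\phi_{2n}^*(z)\bigr)}{\sqrt{2(1-\gamma_{2n-1})}},\qquad z=e^{i\theta},\quad n\ge1 .
\]
Since $\sup_j|\gamma_j|<1$, we have $|P_n(\cos\theta)|\le C(\rho)M(e^{i\theta})$. The map $e^{i\theta}\mapsto\cos\theta$ sends $\sigma$ to $\rho\,dx$, so Theorem \ref{main} applies.
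\end{proof}

\part*{Some open problems}

\begin{enumerate}
\item For $\sigma\in S_\delta$, the set $\{M=\infty\}$ is a $G_\delta$ set of measure zero. Does every such set occur?
\item What is the exact order of $\sup_{\sigma\in S_\delta}\int M^2dm$ as $\delta\to0$? In particular, is the logarithm in Theorem \ref{stek} necessary?
\item We did not try to optimize $C(\eta)$. What is the best function $\nu$ in \eqref{wq}?
\end{enumerate}

\part*{Appendix.}

Here we prove Lemma \ref{tree}. Its second claim is a local form of Zygmund's theorem on the exponential integrability of conjugate functions \cite[Chapter VII]{Zy}.

\begin{proof}[Proof of Lemma \ref{tree}]
We regard all functions as functions of $x+is$ in the upper half-plane, where $\zeta=e^{i(x+is)}$. For an automorphism $\tau$ of $\D$, the functions
\[
F=\tau\circ f_n,\qquad G=\overline{\tau\bigl(\overline{f_n^-}\bigr)}
\]
are analytic. Suppose that $(\theta,y,n)$ is $\e$-light. By Lemma \ref{left}, the harmonic function $F-\overline G$ is bounded by $8\e$ on $\Gamma(\theta,y)$. If $x+is$ belongs to the smaller cone
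\[
\Gamma'(\theta,y)=\{x+is:\ y\le s\le1,\ |x-\theta|\le s\},
\]
then the disk of radius $s/2$ centered at this point lies in $\Gamma(\theta,y)$. The gradient estimate for harmonic functions gives, uniformly in $\tau$,
\[
|F-\overline G|\le8\e,\qquad|F'|\lesssim\e/s\qquad\text{on }\Gamma'(\theta,y).\tag{A.1}
\]
Choosing $\tau$ so that $F(\theta+is)=0$, we see that the hyperbolic speed of $s\mapsto f_n(\theta,s)$ is $\lesssim\e/s$. This proves the first claim.

For the second one, we view $J$ as a real interval. By the Vitali covering lemma, it suffices to prove that
\[
\sum_jy_j\lesssim r\exp(-c/\sqrt\e)
\]
for any finite family of points $\theta_j\in Y$, with heights $y_j<r$ as in the definition of $Y$, for which the intervals $[\theta_j-2y_j,\theta_j+2y_j]$ are disjoint. On $J'=[\min\theta_j-r,\ \max\theta_j+r]$, define
\[
\psi(x)=\min_j\max(y_j,|x-\theta_j|).
\]
This function is $1$-Lipschitz and does not exceed $r$. It equals $r$ at the endpoints of $J'$, and it equals $y_j$ for $|x-\theta_j|\le y_j$. Its graph and the segment $J'+ir$ lie in $\bigcup_j\Gamma'(\theta_j,y_j)$.

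Choose $\tau$ so that $F(\theta_1+ir)=0$. By (A.1), we have $|F|+|G|\lesssim\e$ on $J'+ir$. Then the definition of $Y$ and (A.1) give
\[
|F(x+iy_j)|\ge\sqrt\e/2,\qquad|x-\theta_j|\le y_j.\tag{A.2}
\]
Let $U$ be any of the four analytic functions $\pm(F+G)/(16\e)$, $\pm i(F-G)/(16\e)$. By (A.1), $|\Im U|\le1/2$ on the graph of $\psi$. Cauchy's theorem yields
\[
\int_{J'}e^{U(x+i\psi(x))}\bigl(1+i\psi'(x)\bigr)\,dx=\int_{J'}e^{U(x+ir)}dx=O(r).
\]
The real part of the first integrand is at least $(\cos\frac12-\sin\frac12)\,e^{\Re U}$. Hence,
\[
\int_{J'}e^{\Re U(x+i\psi(x))}dx\lesssim r .
\]
On the graph, the real parts of the four functions $U$ equal $\pm\Re F/(8\e)+O(1)$ and $\pm\Im F/(8\e)+O(1)$. At each point in (A.2), one of them is at least $c/\sqrt\e$. Adding the four estimates, we get $e^{c/\sqrt\e}\sum_jy_j\lesssim r$, as required.
\end{proof}

\end{document}
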